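\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=30truemm,bottom=30truemm,left=25truemm,right=25truemm]{geometry}
\allowdisplaybreaks
\theoremstyle{definition}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Cor}{Corollary}[section]
\newtheorem{Assu}{Assumption}[section]
\newtheorem{Rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{{\bf R}}
\newcommand{\N}{{\bf N}}
\newcommand{\J}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ep}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\va}{v_{\rm ap}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\begin{flushleft}
{\Large\bf Failure of the linear decay rate for defocusing long-range nonlinear Schr\"odinger equations, with and without time-decaying harmonic potentials}
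\end{flushleft}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the defocusing nonlinear Schr\"odinger equation of the critical long-range order in dimensions $d\ge3$, with or without a time-decaying harmonic potential. For $d\le3$, small localized solutions are known to decay at the linear rate and to have a bounded asymptotic profile, and the modified scattering operator is built on these two facts. We prove that both fail for large solutions in every dimension $d\ge3$. For each $k$ we construct a solution with $k$ derivatives and $k$ moments in $L^2$ which decays more slowly than linear waves by a power of $t$, and whose asymptotic profile has a power singularity. For instance, the equation $i\partial_tu+\frac12\Delta u=|u|^{2/3}u$ on $\R^3$ has such solutions with $\norm{u(t)}_\infty\sim t^{-3/2+\mu}$ and $\mu>0.036$. The mechanism is a self-similar implosion of a compressible Euler flow, which takes place at $t=\infty$.
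\end{abstract}

\begin{flushleft}
2020 \textit{Mathematics Subject Classification}: 35Q55, 35B40, 35P25, 35C06.

\textit{Key words and phrases}: nonlinear Schr\"odinger equation; time-decaying harmonic potential; long-range scattering; large data; implosion
\end{flushleft}

\section{Introduction}
\subsection{Setting and background}
We study large solutions of
\begin{equation}\tag{NLS}\label{NLS}
i\partial_tu+\frac12\Delta u-\sigma(t)\frac{|x|^2}2u=\eta|u|^{p_c}u,\qquad p_c=\frac2{d(1-\lambda)},
\end{equation}
where $x\in\R^d$ and $\eta\in\R$. The real coefficient $\sigma(t)$ behaves like $\lambda(1-\lambda)t^{-2}$ as $t\to\infty$, for some $\lambda<1/2$. The choice $\sigma\equiv0$, $\lambda=0$, $\eta=1$ gives the standard defocusing long-range equation
\begin{equation}\label{free}
i\partial_tu+\frac12\Delta u=|u|^{2/d}u .
\end{equation}

Linear waves spread over the region $|x|\lesssim t^{1-\lambda}$, and the linear decay rate is
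\begin{equation}\label{decay}
\norm{u(t)}_\infty\lesssim t^{-\frac d2(1-\lambda)} .
\end{equation}
At this rate $|u|^{p_c}$ has size $1/t$. One therefore expects $u$ to approach a wave with a logarithmic phase,
\begin{equation}\label{asym}
u_p[\varphi](t,x)=t^{-\frac d2(1-\lambda)}e^{i(1-\lambda)\frac{|x|^2}{2t}}\varphi(y)\,e^{-i\eta|\varphi(y)|^{p_c}\log t},\qquad y=\frac x{t^{1-\lambda}} .
\end{equation}
Up to normalization, the \emph{asymptotic profile} $\varphi$ is the Fourier transform of the final state.

For small data and $d\le3$ this picture is established. Without the potential, the final state problem was solved by Ozawa \cite{O} and Ginibre and Ozawa \cite{GO}, and the initial value problem by Hayashi and Naumkin \cite{HN98}. The modified scattering operator was constructed in \cite{Ca01,HN06}. With the potential, the two problems were treated in \cite{Ka,KMu}. Kawamoto and Miyazaki \cite{KM} then constructed the modified scattering operator, assuming $\lambda>-1/3$ when $d=3$. Their main step is that a solution which is small in a weighted space of order above $d/2$ satisfies \eqref{decay} and has a profile in $H^\delta$ for some $\delta>d/2$. This regularity puts the range of the inverse wave operator in the same scale of spaces as the domain of the wave operator.

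The natural question is whether the smallness can be removed. For $\eta<0$, standing waves show that it cannot. For $\eta>0$ and $\sigma\equiv0$ there is a good deal of positive evidence.
\begin{itemize}
\item For $d=1$, Deift and Zhou \cite{DZ} proved \eqref{decay} and \eqref{asym} for arbitrary data in a weighted Sobolev space, using integrability.
\item In every dimension, the pseudo-conformal law gives the linear decay rate in $L^q$, $2\le q\le2+2/d$, for data of any size (see \cite{B}).
\item Cazenave and Naumkin \cite{CN} obtained \eqref{decay} and \eqref{asym} in every dimension for large, non-vanishing, rapidly oscillating data.
\item The smallness has been removed from the final state problem by Kawamoto and Mizutani \cite{KMi} for $d=1$, and by Shen and Wu \cite{SW} for $d\le3$.
\end{itemize}
For general large data and $d\le2$, Georgiev and Ozawa \cite{GeO} proved completeness with \eqref{decay} as a hypothesis. We know of no previous example of a regular, localized solution of \eqref{free} that violates \eqref{decay}.

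We show that such solutions exist for every $d\ge3$ and every $\lambda<1/2$.

\subsection{Main results}
\begin{Assu}\label{A}
We have $d\ge3$ and $\eta>0$. There are $\lambda<1/2$ and $t_0>0$ such that $\sigma(t)=\lambda(1-\lambda)t^{-2}$ for all $t\ge t_0$.
\end{Assu}

This covers $\sigma\equiv0$, and the model potential of \cite{KM} for every value $\lambda(1-\lambda)<1/4$ of its coefficient. We prescribe data at $t=t_0$ and measure them in
\[
\Sigma^k=\{f\mid x^\alpha\partial^\kappa f\in L^2(\R^d)\text{ for }|\alpha|+|\kappa|\le k\}.
\]
Since $p_c<4/d$, the initial value problem is globally well-posed in $L^2$ \cite{Ts,Ca11}. The solutions below are bounded on bounded time intervals, so they are the solutions given by that theory. Set
\begin{equation}\label{gstar}
\ell=\frac4{p_c}=2d(1-\lambda)>d,\qquad
\gamma_*=\frac{(d-2)^2}{d(\ell+d-2)+2\sqrt{(d-1)\ell(\ell+2d-4)}} .
\end{equation}

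\begin{Thm}[Implosion at infinite time]\label{main}
Suppose Assumption \ref{A}. Let $k\ge2$ be an integer, $n=k+d$, and $0<\gamma_0<\gamma_*$. Then there exist $\gamma\in(\gamma_0,\gamma_*)$ and a radial solution $u\in C([t_0,\infty);\Sigma^k)$ of \eqref{NLS} with the following properties, where
\[
a=\frac{1-\gamma}2,\qquad \beta=\frac\gamma{ap_c}\in\Big(0,\frac d2\Big).
\]
\begin{enumerate}
\item[(i)] For all $t\ge t_0$ and $y\in\R^d$,
\begin{equation}\label{pointwise}
|u(t,t^{1-\lambda}y)|\sim t^{-\frac d2(1-\lambda)}\big(t^{-a(1-2\lambda)}+|y|\big)^{-\beta}\J y^{\beta-n}.
\end{equation}
In particular,
\[
\norm{u(t)}_\infty\sim t^{-\frac d2(1-\lambda)+\mu},\qquad \mu=\frac{(1-2\lambda)\gamma}{p_c}>0 .
\]
\item[(ii)] There is $\varphi_+\in L^2$ such that $\norm{u(t)-u_p[\varphi_+](t)}_2\to0$ as $t\to\infty$, and
\[
|\varphi_+(y)|\sim|y|^{-\beta}\J y^{\beta-n}.
\]
\end{enumerate}
\end{Thm}

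\begin{Rem}
The solution has no zeros. This is why it can keep $k$ derivatives although the nonlinearity is not smooth at $u=0$.
\end{Rem}

\begin{Rem}
The solution depends on $k$, and we do not construct a single Schwartz datum with these properties. The method gives nothing for $d\le2$; note that $\gamma_*=0$ when $d=2$. By \cite{DZ}, the theorem is false for \eqref{free} when $d=1$.
\end{Rem}

Consequently, no finite amount of regularity and localization can replace the smallness in the completeness results of \cite{HN98,HN06,KM}.

\begin{Cor}\label{cor1}
Suppose Assumption \ref{A}. Let $k\ge2$ and $q_*<q\le\infty$, where
\[
q_*=\frac{1-\gamma_*}{(1-\lambda)\gamma_*}.
\]
Then there is a solution $u\in C([t_0,\infty);\Sigma^k)$ of \eqref{NLS} with the following properties.
\begin{enumerate}
\item[(i)] $t^{d(1-\lambda)(\frac12-\frac1q)}\norm{u(t)}_q\to\infty$ as $t\to\infty$.
\item[(ii)] There are no $\varphi\in L^2\cap L^q$ and real function $\Theta(t,x)$ such that
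\[
\norm{u(t)-t^{-\frac d2(1-\lambda)}e^{i\Theta(t,x)}\varphi(x/t^{1-\lambda})}_2\to0 .
\]
In particular, $u$ has no profile in $H^\delta$ with $\delta\ge d/2$, whatever phase correction is used.
\end{enumerate}
Moreover, there is a set of $C_c^\infty$ data, bounded in $\Sigma^k$, on which \eqref{decay} does not hold with a uniform constant.
\end{Cor}

Without the potential, the result reads as follows.

\begin{Cor}\label{cor2}
Let $d\ge3$, $k\ge2$ and
\[
0<\mu_0<\mu_*=\frac{d(d-2)^2}{2d(3d-2)+8(d-1)\sqrt{2d}} .
\]
Then there are $\mu\in(\mu_0,\mu_*)$ and radial data $u(0)\in\Sigma^k$, arbitrarily small in $H^k$, for which the solution of \eqref{free} satisfies $\norm{u(t)}_\infty\sim\J t^{-\frac d2+\mu}$ for all $t\ge0$.
\end{Cor}

\begin{Rem}
For \eqref{free} with $d=3$ we have $\mu_*=3/(42+16\sqrt6)=0.0369\ldots$ and $q_*=20+8\sqrt6$. As $d\to\infty$ we have $\mu_*/d\to1/6$ and $q_*\to2$. Thus in high dimensions the linear rate fails in $L^q$ for exponents $q$ close to the range covered by the pseudo-conformal law.
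\end{Rem}

\subsection*{Notations}
We write $p=p_c$, $F(z)=|z|^pz$, $\J y=(1+|y|^2)^{1/2}$ and $\norm{\cdot}_q=\norm{\cdot}_{L^q(\R^d)}$. The size of a Hessian is measured by its operator norm. The notation $A\lesssim B$ means $A\le CB$, and $A\sim B$ means $A\lesssim B\lesssim A$. The constant $C$ may depend on all fixed parameters, including $\gamma$, but never on the time and space variables. When a constant or an exponent has to be independent of $\gamma$, we say so.

\subsection{Strategy on the proof of main results}
A lens transform turns \eqref{NLS} into
\begin{equation}\label{V}
i\partial_\tau v+\frac12\Delta v=\frac1\tau F(v),
\end{equation}
where $t\to\infty$ corresponds to $\tau\downarrow0$. Estimate \eqref{decay} says that $v$ is bounded. We make $v$ grow like $\tau^{-\gamma/p}$ in a ball of radius $\tau^a$. Since $a<1/2$, the quantum pressure there has relative size $\tau^{2\gamma}$. To leading order, the amplitude and the phase of $v$ then solve the compressible Euler equations with a pressure proportional to $1/\tau$. The proof has three steps.

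First, we find a self-similar solution of this Euler system. It crosses a sonic sphere, where it is only finitely differentiable. The number of derivatives tends to infinity as $\gamma\uparrow\gamma_*$. The key point is that the gradient of the velocity stays \emph{bounded uniformly} in this limit.

Second, we add finitely many corrections. They account for the quantum pressure, and they join the imploding core to a wave with a logarithmic phase. The result solves \eqref{V} up to an error $O(\tau^N)$. Each correction costs derivatives on the sonic sphere.

Third, we solve for the remainder, starting from $\tau=0$. Thanks to the defocusing sign, the linearized flow loses only a power $\tau^{-M}$, and $M$ is controlled by the gradient of the velocity alone. We can therefore fix $M$ first, then $N$, and only then take $\gamma$ so close to $\gamma_*$ that the required derivatives are available.

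Several ideas are borrowed. Euler implosions were first used for defocusing equations by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS2}, who proved finite-time blow-up in the energy-supercritical case; see \cite{BCGS} for recent blow-up results in low dimensions. The phase plane with a degenerating sonic point is studied in \cite{MRRS1} for the autonomous Euler equations. Solving backward from a high-order approximation of an implosion is the approach of Shao, Wei and Zhang \cite{SWZ} to the supercritical wave equation. A linearized energy close to ours appears in \cite{KMi}, and polynomially decaying non-vanishing amplitudes are used in \cite{CN}. The works \cite{MRRS2,SWZ} rest on $C^\infty$ profiles, whose existence is delicate. The uniform gradient bound allows us to use $C^k$ profiles, which come from an elementary barrier argument for all $d\ge3$ and $\lambda<1/2$.

\subsection{Organization of this paper}
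Section \ref{S2} contains the reductions and some tools from ordinary differential equations. The self-similar profile is constructed in Section \ref{S3} and the approximate solution in Section \ref{S4}. In Section \ref{S5} we construct the exact solution and prove the main results. Appendix \ref{App} proves a lemma on singular linear equations.

\section{Preliminaries}\label{S2}
\subsection{The lens transform}
\begin{Lem}\label{lens}
Let $c=((1-2\lambda)/\eta)^{1/p}$, $\tau(t)=t^{2\lambda-1}/(1-2\lambda)$ and
\begin{equation}\label{uv}
u(t,x)=c\,t^{-\frac d2(1-\lambda)}e^{i(1-\lambda)\frac{|x|^2}{2t}}\,\overline{v\big(\tau(t),x/t^{1-\lambda}\big)} .
\end{equation}
Then $u$ solves \eqref{NLS} on $[t_0,\infty)$ if and only if $v$ solves \eqref{V} on $(0,\tau(t_0)]$.
\end{Lem}
\begin{proof}
The function $\zeta=t^{1-\lambda}$ solves $\zeta''+\sigma\zeta=0$, and $\zeta^{dp/2}=t$. Hence the substitution $u=c\zeta^{-d/2}e^{i\zeta'|x|^2/(2\zeta)}\tilde v(t,x/\zeta)$ turns \eqref{NLS} into
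\[
i\partial_t\tilde v+\frac1{2\zeta^2}\Delta\tilde v=\frac{1-2\lambda}{t}F(\tilde v).
\]
It remains to use $d\tau/dt=-\zeta^{-2}$ and $(1-2\lambda)\zeta^2/t=1/\tau$, and to take complex conjugates.
\end{proof}

Equation \eqref{V} is invariant under $v(\tau,y)\mapsto v(\theta^2\tau,\theta y)$, $\theta>0$. So it suffices to construct $v$ on some interval $(0,\tau_0]$.

\subsection{Equations for the amplitude and the phase}
For real functions $b$ and $\phi$, put $h=e^{pb}$ and
\begin{align}
\cE_1&=\tau\Big(\partial_\tau b+\nabla\phi\cdot\nabla b+\frac12\Delta\phi\Big)=\frac\tau{ph}\Big(\partial_\tau h+\nabla\phi\cdot\nabla h+\frac p2h\Delta\phi\Big),\label{E1}\\
\cE_2&=\tau\partial_\tau\phi+h+\frac\tau2|\nabla\phi|^2-\tau\cQ(h),\qquad \cQ(h)=\frac12\Delta b+\frac12|\nabla b|^2 .\label{E2}
\end{align}
A direct computation shows that $v=e^{b+i\phi}$ satisfies
\begin{equation}\label{resid}
i\partial_\tau v+\frac12\Delta v-\frac1\tau F(v)=\cE v,\qquad \cE=\frac{i\cE_1-\cE_2}\tau .
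\end{equation}
Let $a=(1-\gamma)/2$, $z=y/\tau^a$ and $\ep=\tau^{2\gamma}$. If $h=\tau^{-\gamma}H(\ep,z)$ and $\phi=\tau^{-\gamma}\Phi(\ep,z)$, then
\begin{equation}\label{selfsim}
\begin{aligned}
ph\,\cE_1&=\tau^{-\gamma}\Big(\mathcal DH+\nabla\Phi\cdot\nabla H+\frac p2H\Delta\Phi\Big),\\
\cE_2&=\tau^{-\gamma}\Big(\mathcal D\Phi+H+\frac12|\nabla\Phi|^2-\ep\cQ(H)\Big).
\end{aligned}
\end{equation}
Here $\mathcal D=2\gamma\ep\partial_\ep-\gamma-az\cdot\nabla$, and the spatial derivatives on the right are taken in $z$. At $\ep=0$ we obtain the profile equations
\begin{equation}\label{prof}
\begin{aligned}
-\gamma H_0+(\nabla\Phi_0-az)\cdot\nabla H_0+\frac p2H_0\Delta\Phi_0&=0,\\
-\gamma\Phi_0-az\cdot\nabla\Phi_0+\frac12|\nabla\Phi_0|^2+H_0&=0 .
\end{aligned}
\end{equation}

\subsection{Some tools}
We use three classical facts.
\begin{enumerate}
\item[(T1)] The unstable manifold of a saddle of an analytic planar vector field is analytic \cite[Chapter 13]{CL}.
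\item[(T2)] Suppose that an equilibrium of a real analytic planar vector field has eigenvalues $-\Lambda_2<-\Lambda_1<0$ with $\Lambda_2/\Lambda_1\notin\N$. Then the field is linear in suitable real analytic local coordinates (Poincar\'e's theorem, \cite[Chapter 5]{Ar}).
\item[(T3)] If $A,B,G$ are analytic near $0$ and $A(0)>0$, then $\varsigma\Phi_{\varsigma\varsigma}+A\Phi_\varsigma+B\Phi=G$ has a solution which is analytic near $\varsigma=0$ (Frobenius' method, \cite[Chapter 4]{CL}).
\end{enumerate}
The next lemma is proved in Appendix \ref{App}.

\begin{Lem}\label{sing}
Let $j\ge1$, and let $A,B,G$ be real $C^j$ functions near $\xi=0$ with $A(0)>j$. Then every solution of
\[
\xi\Phi''=A\Phi'+B\Phi+G
\]
on a left neighborhood of $0$ extends across $0$ as a solution of class $C^{j+1}$.
\end{Lem}

We write $f\in\cS^\rho$ if $f$ is smooth for large $|z|$ and $|\partial^\kappa f(z)|\lesssim|z|^{\rho-|\kappa|}$ there for every $\kappa$. We set $\cS^{\rho+}=\bigcap_{\rho'>\rho}\cS^{\rho'}$.

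\section{Construction of the self-similar profile}\label{S3}
\subsection{Reduction to a planar system}
Let $r=|z|$ and $\xi=\log r$. A prime denotes $d/d\xi$. For unknown functions $w(\xi)$ and $Y(\xi)>0$, set
\[
w_0=\frac{\ell\gamma}{2d},\qquad s=a-w,\qquad m=d(w-w_0),\qquad D=Y-s^2,
\]
\[
Q(w)=w(1-w)-sm=(d-1)w^2-\big(d(a+w_0)-1\big)w+daw_0 .
\]
We consider the system
\begin{equation}\label{ode}
w'=W,\qquad Y'=2Y(T-1),\qquad\text{where}\quad W=\ell sT-m,\quad \ell DT=Q(w).
\end{equation}
Given a solution, define
\begin{equation}\label{HPhi}
H_0=\frac\ell2r^2Y,\qquad \gamma\Phi_0=H_0+r^2\Big(\frac{w^2}2-aw\Big).
\end{equation}
Then $H_0'=2TH_0$. Since $\ell YT-sW=w(1-w)$, we also get $\Phi_0'=r^2w$, that is, $\nabla\Phi_0=wz$. The second equation of \eqref{prof} is now the definition of $\Phi_0$. The first one follows from
\begin{equation}\label{div}
\frac p2\Delta\Phi_0=\frac2\ell(W+dw)=2sT+\gamma .
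\end{equation}
System \eqref{ode} is singular on the sonic set $D=0$. Our goal is the following.

\begin{Prop}\label{profile}
Let $k_0\ge2$ be an integer and $0<\gamma_0<\gamma_*$. There exist $\gamma\in(\gamma_0,\gamma_*)$ and a solution $(w,Y)\in C^{k_0}(\R)$ of \eqref{ode} with $Y>0$ such that the following hold.
\begin{enumerate}
\item[(i)] Near $r=0$, the functions $w$, $H_0$, $\Phi_0$ are analytic in $r^2$, and $H_0(0)>0$.
\item[(ii)] $D$ vanishes at a single point $\xi_0$, and the solution is smooth elsewhere. At $\xi_0$ we have $D'=-\Lambda_1<0$, $s>0$, $s^2>k_0\Lambda_1$, $T\ge0$ and $W\ge0$.
\item[(iii)] As $\xi\to\infty$, the functions $w$, $Y$, $T+\gamma/(2a)$ and all their derivatives are $O(\xi e^{-\xi/a})$. Moreover, $H_0\sim\J z^{-\gamma/a}$, $H_0\in\cS^{-\gamma/a}$ and $\Phi_0\in\cS^{-\gamma/a+}$.
\item[(iv)] $\norm{\nabla^2\Phi_0}_\infty\le C_0:=3\ell(d+1)$.
\end{enumerate}
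\end{Prop}

The constant $C_0$ does not depend on $k_0$ or $\gamma$.

\subsection{Invariant regions}
\begin{Lem}\label{roots}
Let $0<\gamma\le\gamma_*$. Then $\gamma<1/2$, and $Q$ has real roots with $w_0<w_1\le w_2<a$. The roots coincide only for $\gamma=\gamma_*$. With $\bar w=(w_1+w_2)/2$, we have
\begin{equation}\label{mls}
Q_w\le0\quad\text{and}\quad 0<m<\ell s\qquad\text{for }w_0<w\le\bar w .
\end{equation}
\end{Lem}
\begin{proof}
By \eqref{gstar}, $\gamma_*<\frac{d-2}{\ell+d-2}<\frac d{\ell+d}<\frac12$. In particular $w_0<a$. Four times the discriminant of $Q$ equals
\[
\big(d-2+(\ell-d)\gamma\big)^2-4(d-1)\ell\gamma(1-\gamma).
\]
This is a convex quadratic in $\gamma$ whose smaller zero is $\gamma_*$. Since $2(d(a+w_0)-1)=d-2+(\ell-d)\gamma>0$, both roots of $Q$ are positive. Their product is less than $1$ and $Q(1)>0$, so both are less than $1$. Hence $sm=w(1-w)>0$ at a root, which means $w_0<w<a$.

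Finally, for $w\le\bar w$ we have $0\ge Q_w=1-2w+m-ds$. As $w<1/2$, this gives $m<ds<\ell s$.
\end{proof}

From now on $\gamma<\gamma_*$. Where $D\ne0$, system \eqref{ode} implies
\begin{gather}
DW=sQ-mD=sw(1-w)-mY,\qquad D'=2Y(T-1)+2sW,\label{DW}\\
\ell DT'=(Q_w-2\ell sT)W+2\ell YT(1-T).\label{DT}
\end{gather}
Introduce a new time whose derivative, denoted by a dot, is $D\,d/d\xi$. In the variables $(w,D)$ we obtain the polynomial system
\begin{equation}\label{poly}
\dot w=sQ-mD,\qquad \dot D=2(D+s^2)(Q/\ell-D)+2s(sQ-mD).
\end{equation}
It has the equilibrium $P=(w_1,0)$. At a point with $w_0<w\le\bar w$, $Y>0$ and $D\ne0$, we deduce from \eqref{mls} and \eqref{DT} that
\begin{align}
T=1&\ \Longrightarrow\ W>0\ \text{ and }\ \dot T<0,\label{bar1}\\
W=0&\ \Longrightarrow\ 0<T<1\ \text{ and }\ \dot W=\ell s\dot T>0 .\label{bar2}
\end{align}

\begin{Lem}\label{trap}
A solution of \eqref{poly} that starts in
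\[
\Omega=\{w_0<w<\bar w,\ D\ne0,\ W>0,\ T<1\}
\]
stays in $\Omega$ for all positive times and converges to $P$.
\end{Lem}
\begin{proof}
In $\Omega$ we have $0<m/(\ell s)<T<1$. So $D$ has the sign of $Q$, and
\begin{equation}\label{cone}
D(w-w_1)<0,\qquad |Q|/\ell<|D|<s|Q|/m .
\end{equation}
If $D<0$, then \eqref{DW} gives $mY\ge sw(1-w)$. Hence $Y>0$ in $\Omega$ and on the parts of its boundary that matter below.

Since $\dot w=DW$, the variable $w$ moves monotonically toward $w_1$, and the orbit is bounded by \eqref{cone}. It cannot reach $w=w_1$ or $D=0$ in finite time, because by \eqref{cone} it would then be at the equilibrium $P$. It cannot leave through $T=1$ or $W=0$, by \eqref{bar1} and \eqref{bar2}.

Let $w_\infty$ be the limit of $w$. The $\omega$-limit set is invariant, and $\dot w=0$ on it. If $w_\infty\ne w_1$, then $W=0$ on this set, contradicting \eqref{bar2}. Thus $w\to w_1$, and $D\to0$ by \eqref{cone}.
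\end{proof}

\subsection{Proof of Proposition \ref{profile}}
\emph{Step 1. The inner orbit.} With $\hat Y=1/Y$, system \eqref{ode} reads
\[
w'=\ell sT-m,\qquad \hat Y'=2\hat Y(1-T),\qquad T=\frac{\hat YQ}{\ell(1-\hat Ys^2)} .
\]
The point $(w_0,0)$ is a saddle with eigenvalues $-d$ and $2$. By (T1), its unstable manifold is an analytic graph
\[
w=w_0+\frac{(a-w_0)Q(w_0)}{d+2}\hat Y+O(\hat Y^2),\qquad Q(w_0)>0 .
\]
Take the branch $\hat Y>0$. Separation of variables in $\hat Y'=2\hat Y(1+O(\hat Y))$ shows that $\hat Y/r^2$ is a positive analytic function of $r^2$. This gives (i). For small $r$ we have $w>w_0$, $D>0$, $W>0$ and $T<1$. By Lemma \ref{trap}, the orbit stays in $\Omega$ and tends to $P$ from the side $w<w_1$.

\medskip\noindent
\emph{Step 2. The outer orbit.} Consider the orbit through the point $w=\bar w$, $D=sQ/m<0$. There $W=0$ and $Y=sw(1-w)/m>0$. By \eqref{bar2} it enters $\Omega$ in the forward time of \eqref{poly}, that is, for decreasing $\xi$. It then tends to $P$ from the side $w>w_1$.

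We now follow it for increasing $\xi$. As long as $w>w_1$ and $D<0$, \eqref{bar2} gives $W'<0$ at every zero of $W$. So $W<0$, and $0<T<m/(\ell s)$. By \eqref{mls}, $T$ stays below a constant less than $1$. Hence $Y$ decays exponentially and $D'<0$, so that $D$ stays away from $0$. If $w>w_1$ held forever, \eqref{DW} would make $W$ eventually less than a negative constant, which is absurd. So $w=w_1$ at some $\xi_1$. Put $s_1=a-w_1$; then $Y(\xi_1)<s_1^2$.

On $\{w=w_1,\ D<0\}$ we have $W=-m<0$. Thus for $\xi>\xi_1$, as long as $D<0$, we have $w<w_1$, $T<0$ and $Y'<-2Y$. It follows that
\[
-D>(w_1-w)(s+s_1)+\big(s_1^2-Y(\xi_1)\big).
\]
So $D$ stays away from $0$. Using $Q=(d-1)(w_1-w)(w_2-w)$ and $w_2-w<s$, we also get
\[
|T|\le\frac{d-1}\ell<1 .
\]
At $w=-d$ we would have $s>1>Y$, and \eqref{DW} would give $W>0$. Hence $w>-d$, and the orbit exists for all large $\xi$.

By \eqref{DW}, $w'=-w(1-w)/s+O(Y)$. Since $(1-w)/s\ge1$ and $Y\lesssim e^{-2\xi}$, we have $w=O(e^{-\xi})$. The function $T$ is smooth in $(w,Y)$ near $(0,0)$, where it equals $-\gamma/(2a)$. Therefore
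\[
Y'=\Big(-\frac1a+O(e^{-\xi})\Big)Y,\qquad w'=\Big(-\frac1a+O(e^{-\xi})\Big)w+O(Y).
\]
This yields $Y\sim e^{-\xi/a}$ and $w=O(\xi e^{-\xi/a})$. Every $\xi$-derivative of $w$, $Y$ or $T$ is a smooth function of $(w,Y)$ vanishing at $(0,0)$. Now (iii) follows from \eqref{HPhi}, $H_0'=2TH_0$ and $2-1/a=-\gamma/a$.

\medskip\noindent
\emph{Step 3. The sonic point.} The linearization of \eqref{poly} at $P$ is
\[
\begin{pmatrix}sQ_w&-m\\ 2s^2(1+1/\ell)Q_w&-2s(s+m)\end{pmatrix}.
\]
Its trace is $sQ_w-2s(s+m)$ and its determinant is $-2s^2Q_w(s-m/\ell)>0$. As $\gamma\uparrow\gamma_*$, we have $Q_w(w_1)\uparrow0$, while $s$ and $m$ have positive limits by Lemma \ref{roots}. So for $\gamma$ near $\gamma_*$ the eigenvalues are $-\Lambda_2<-\Lambda_1<0$. They depend continuously on $\gamma$, $\Lambda_1$ tends to $0$, and $\Lambda_2$ has a positive limit. We choose $\gamma\in(\gamma_0,\gamma_*)$ such that, at $P$,
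\[
\Lambda_2/\Lambda_1\in(k_0+1,\infty)\setminus\N,\qquad s^2>k_0\Lambda_1,\qquad \Lambda_2+sQ_w>0 .
\]

The eigenvector for $-\Lambda_j$ is $(1,e_j)$ with $e_j=(\Lambda_j+sQ_w)/m$. By (T2) there are analytic coordinates with
\[
\dot X_j=-\Lambda_jX_j,\qquad (w-w_1,D)=X_1(1,e_1)+X_2(1,e_2)+O(|X|^2).
\]
Since $e_2>0$, \eqref{cone} shows that neither of our two orbits lies on $X_1=0$. So they are given by $X_2=c_\pm|X_1|^{\Lambda_2/\Lambda_1}$, with $X_1<0$ on the inner orbit and $X_1>0$ on the outer one. Using \eqref{cone} again, we find $e_1<0$.

Together with $P$, the two orbits form a $C^{k_0+1}$ curve parametrized by $X_1$. Along it,
\[
\frac{d\xi}{dX_1}=-\frac D{\Lambda_1X_1}
\]
is a $C^{k_0}$ function whose value at $X_1=0$ is $-e_1/\Lambda_1>0$. Hence both orbits reach $P$ at a finite value of $\xi$. After translating the outer one in $\xi$, they join at some $\xi_0$ into a $C^{k_0}$ solution of \eqref{ode}, and $D'(\xi_0)=-\Lambda_1$. The signs of $T$ and $W$ at $\xi_0$ follow by continuity from $\Omega$. This proves (ii).

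\medskip\noindent
\emph{Step 4. The uniform bound.} On the whole solution we have shown that $|w|\le d$ and $|T|\le1$. Hence $|W|\le\ell|s|+|m|\le2\ell(d+1)$. The eigenvalues of $\nabla^2\Phi_0$ are $w$ and $w+W$, and (iv) follows.\qed

\section{Construction of the approximate solution}\label{S4}
Set
\[
R=\tau^a+|y|,\qquad R_1=\min\{1,R\},\qquad \beta=\frac\gamma{ap}=\frac{dw_0}{2a}<\frac d2 .
\]
For $\tau\le1$ we have $R\sim R_1\J y$. Since $\gamma<1/2$, we also have $\gamma/a<2$.

\begin{Prop}\label{approx}
Let $n,K,N$ be positive integers and $0<\gamma_0<\gamma_*$. There exist $\gamma\in(\gamma_0,\gamma_*)$, $\tau_1\in(0,1]$ and real radial $C^1$ functions $b,\phi$ on $(0,\tau_1]\times\R^d$ such that
\begin{align}
e^b&\sim R_1^{-\beta}\J y^{-n},\label{a1}\\
|\partial^\kappa b|+|\partial^\kappa\phi|&\lesssim\tau^{-\gamma/2}R_1^{-\gamma/a-|\kappa|}\lesssim\tau^{-|\kappa|}&&(1\le|\kappa|\le K+4),\label{a2}\\
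\tau\norm{\nabla^2\phi}_\infty&\le C_0+C\tau^\gamma,\label{a3}\\
|\partial^\kappa\cE_1|+|\partial^\kappa\cE_2|&\lesssim\tau^N\J y^{-N}&&(|\kappa|\le K+2).\label{a4}
\end{align}
Here $\partial=\partial_y$, and all the derivatives that appear are continuous.
\end{Prop}

We may assume that $\gamma_0\ge\gamma_*/2$. Fix
\[
L=12N+K+2,\qquad J=\lceil(L+1)/\gamma_*\rceil,\qquad k_0=3J+L+2 .
\]
These numbers do not depend on $\gamma$. We take $\gamma$, $H_0$ and $\Phi_0$ from Proposition \ref{profile}.

\subsection{Corrections in the core}
Let $\nu_j=(2j-1)\gamma$. We insert $H=\sum\ep^jH_j$ and $\Phi=\sum\ep^j\Phi_j$, with radial coefficients, into \eqref{selfsim}. By \eqref{HPhi} and \eqref{div}, the coefficients of $\ep^j$, $j\ge1$, vanish if and only if
\begin{equation}\label{lin}
\begin{aligned}
B_jH_j-sH_j'+Y\big(\Phi_j''+(d-2+\ell T)\Phi_j'\big)&=f_j,\\
\nu_j\Phi_j-s\Phi_j'+H_j&=g_j .
\end{aligned}
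\end{equation}
Here $B_j=\nu_j+\gamma+2sT$, and
\[
f_j=-\sum_{i=1}^{j-1}\Big(\nabla\Phi_i\cdot\nabla H_{j-i}+\frac p2H_i\Delta\Phi_{j-i}\Big),\qquad
g_j=\cQ_{j-1}-\frac12\sum_{i=1}^{j-1}\nabla\Phi_i\cdot\nabla\Phi_{j-i} .
\]
The function $\cQ_i$ is the coefficient of $\ep^i$ in the formal expansion of $\cQ(H)$. It involves only $H_0,\dots,H_i$.

\begin{Lem}\label{corr}
For $1\le j\le J$, system \eqref{lin} has a radial solution $H_j,\Phi_j\in C^{k_0-3j}(\R^d)$. It is analytic in $r^2$ near $0$, smooth for $\xi\ne\xi_0$, and satisfies
\[
H_j\in\cS^{\nu_j/a},\qquad\Phi_j\in\cS^{\nu_j/a+}.
\]
\end{Lem}
\begin{proof}
The same properties hold for $j=0$, and we argue by induction. The sources $f_j,g_j$ are analytic in $r^2$ near $0$ and of class $C^{k_0-3j+1}$. Since $\nabla\log H_0\in\cS^{-1}$ and $H_i/H_0\in\cS^{2i\gamma/a}$, we have $\cQ_{j-1}\in\cS^{2(j-1)\gamma/a-2}$. Using $\gamma+2a=1$, we get
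\begin{equation}\label{src}
f_j,\ g_j\in\cS^{(\nu_j-1)/a+}.
\end{equation}
We define $H_j$ by the second equation of \eqref{lin}. The first one becomes
\begin{equation}\label{scalar}
D\Phi_j''+A_j\Phi_j'-\nu_jB_j\Phi_j=f_j+sg_j'-B_jg_j,
\end{equation}
where $A_j=Y(d-2+\ell T)+s(B_j+\nu_j+W)$. We solve \eqref{scalar} from the origin outward.

Near the origin, divide \eqref{scalar} by $r^2Y=pH_0/2$ and use the variable $\varsigma=r^2$. Both $1/Y$ and $T$ are analytic in $\varsigma$ and vanish at $0$. So the equation takes the form in (T3) with $A(0)=d/2$, and it has an analytic solution. This solution extends smoothly to all $\xi<\xi_0$.

Near $\xi_0$, write $D=-(\xi-\xi_0)\tilde D$, where $\tilde D\in C^{k_0-1}$ and $\tilde D(\xi_0)=\Lambda_1$. At $\xi_0$ we have $Y=s^2$. Proposition \ref{profile} (ii), together with $d\ge3$ and $\nu_j>0$, gives
\[
A_j/\tilde D\ge s^2/\Lambda_1>k_0\qquad\text{at }\xi_0 .
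\]
By Lemma \ref{sing}, $\Phi_j$ extends across $\xi_0$ with $\Phi_j'\in C^{k_0-3j}$. Then $H_j\in C^{k_0-3j}$ as well. The solution continues to all $\xi>\xi_0$.

As $\xi\to\infty$, the coefficients $D$, $A_j$, $B_j$ tend to $-a^2$, $2a\nu_j$, $\nu_j$. The differences and all their derivatives are $O(\xi e^{-\xi/a})$. The limit of the operator in \eqref{scalar} is therefore $-(a\partial_\xi-\nu_j)^2$. By \eqref{src} and $1/a>2$, the function $\Psi=e^{-\nu_j\xi/a}\Phi_j$ satisfies
\[
\Psi''=\alpha_1\Psi'+\alpha_2\Psi+\alpha_3,
\]
where the $\alpha_i$ and all their derivatives are $O(e^{-\xi})$. Gronwall's inequality shows that $\Psi'$ is bounded, so $\Psi=O(\xi)$. All higher derivatives of $\Psi$ are bounded by the equation. Thus $\Phi_j\in\cS^{\nu_j/a+}$. Finally,
\[
e^{-\nu_j\xi/a}H_j=e^{-\nu_j\xi/a}g_j+s\Psi'-\frac{\nu_j}aw\Psi
\]
is bounded together with all its derivatives. Hence $H_j\in\cS^{\nu_j/a}$.
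\end{proof}

For a positive weight $G(\tau,y)$, write $f\in\cO_l(G)$ if the derivatives $\partial_y^\kappa f$, $|\kappa|\le l$, are continuous and satisfy
\[
|\partial_y^\kappa f|\lesssim GR^{-|\kappa|}.
\]
Weights multiply under products. Since $R\sim\tau^a\J z$, a function $f\in\cS^\rho\cap C^l(\R^d)$ satisfies $f(y/\tau^a)\in\cO_l(\tau^{-a\rho}R^\rho)$. Define
\[
h^{\rm in}=\sum_{j=0}^J\tau^{\nu_j}H_j(y/\tau^a),\qquad \phi^{\rm in}=\sum_{j=0}^J\tau^{\nu_j}\Phi_j(y/\tau^a).
\]
In the region $R\le1$, Lemma \ref{corr} gives
\begin{equation}\label{terms}
\tau^{\nu_j}H_j\in\cO_{L+2}(R^{\nu_j/a}),\qquad \tau^{\nu_j}\Phi_j\in\cO_{L+2}(\tau^{-\gamma/2}R^{\nu_j/a}).
\end{equation}
Also $\tau^{-\gamma}H_0\sim R^{-\gamma/a}$. So there is $y_0\in(0,1/3]$ such that
\[
\Big|\sum_{j=1}^J\ep^jH_j/H_0\Big|\le\frac12\qquad\text{for }R\le3y_0 .
\]
We set $\tau_1=y_0^{1/a}$.

\begin{Lem}\label{inner}
For $\tau\le\tau_1$ and $|y|\le2y_0$, the errors $\cE_1,\cE_2$ of $(h^{\rm in},\phi^{\rm in})$ belong to $\cO_L(\tau^{1/2}R^L)$.
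\end{Lem}
\begin{proof}
In \eqref{selfsim}, all terms of order at most $\ep^J$ cancel. The quadratic terms leave a sum of expressions $\tau^{\nu_j}\tilde f_j(z)$ with $J<j\le2J$. As in \eqref{src}, $\tilde f_j\in\cS^{(\nu_j-1)/a+}$. These expressions belong to $\cO_L(\tau^{1/2}R^{(\nu_{J+1}-1)/a})$.

For the term $\cQ$, write
\[
\log h^{\rm in}=\log(\tau^{-\gamma}H_0)+\log\Big(1+\sum_{j=1}^J\ep^jH_j/H_0\Big),\qquad \ep^jH_j/H_0\in\cO_{L+2}(R^{2j\gamma/a}).
\]
Taylor's formula for the last logarithm gives
\[
\tau\cQ(h^{\rm in})-\sum_{j=1}^J\tau^{\nu_j}\cQ_{j-1}\in\cO_L(\tau R^{2J\gamma/a-2}).
\]
Now $2J\gamma/a-2=(\nu_{J+1}-1)/a\ge L$ by the choice of $J$. Since $1/h^{\rm in}\in\cO_L(1)$, the lemma follows.
\end{proof}

\subsection{Corrections outside the core}
Let $0\le\chi\le1$ be a smooth radial function which equals $1$ for $|y|\le y_0$ and $0$ for $|y|\ge2y_0$. Set
\[
h^0=\chi h^{\rm in}+(1-\chi)\J y^{-np},\qquad \phi^0=\chi\phi^{\rm in}-(1-\chi)\J y^{-np}\log\tau,
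\]
and $b^0=p^{-1}\log h^0$. By \eqref{terms},
\begin{equation}\label{back}
h^0\sim R_1^{-\gamma/a}\J y^{-np},\qquad h^0\in\cO_{L+2}(h^0),\qquad \phi^0\in\cO_{L+2}(\tau^{-\gamma/2}R_1^{-\gamma/a}).
\end{equation}
In particular $\nabla b^0\in\cO_{L+1}(R^{-1})$. We measure the errors in the classes
\[
\cZ(l,j)=\cO_l(R_1^l\omega^j),\qquad \omega=\tau^{1/2}\J y^{-1}.
\]
They decrease as $l$ or $j$ increases. For $|\kappa|\le l$, the weight $R_1^lR^{-|\kappa|}$ is comparable to $R_1^{l-|\kappa|}\J y^{-|\kappa|}$, which is non-decreasing in $\tau$. Hence the operator
\[
\mathcal If(\tau,y)=\int_0^\tau f(\tau',y)\frac{d\tau'}{\tau'}
\]
maps $\cZ(l,j)$ into itself for $j\ge1$. Since $\gamma<1/2$, we also have
\begin{equation}\label{gain}
\tau^{1-\gamma}R^{-2}\lesssim\omega R_1^{-2}.
\end{equation}

\begin{proof}[\bf Proof of Proposition \ref{approx}]
We first show that the errors of $(b^0,\phi^0)$ lie in $\cZ(L,1)$. For $|y|\le y_0$ this is Lemma \ref{inner}. For $|y|\ge y_0$ we have $R_1\sim1$. By \eqref{back} and \eqref{gain}, all terms of \eqref{E1} and \eqref{E2} that contain $y$-derivatives are in $\cO_L(\omega)$. The remaining terms involve
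\[
\tau\partial_\tau h^0=\chi\,\tau\partial_\tau h^{\rm in},\qquad \tau\partial_\tau\phi^0+h^0=\chi\,(\tau\partial_\tau\phi^{\rm in}+h^{\rm in}).
\]
On $y_0\le|y|\le2y_0$, both are in $\cO_L(\tau^{1/2})$. This follows from Lemma \ref{inner} and from \eqref{E1}, \eqref{E2} for $(h^{\rm in},\phi^{\rm in})$.

Next we improve the errors step by step. Let $0\le i<2N$ and $l=L-6i$. Suppose that $(b,\phi)$ satisfies
\begin{equation}\label{ind}
\cE_1,\ \cE_2\in\cZ(l,i+1),\qquad b-b^0,\ \phi-\phi^0\in\cZ(l+4,1).
\end{equation}
This holds for $i=0$ with $(b,\phi)=(b^0,\phi^0)$. By \eqref{back} and $\gamma/a<2$,
\begin{equation}\label{coef}
e^{pb}\in\cO_l(R_1^{-2}),\qquad\nabla b\in\cO_l(R^{-1}),\qquad\nabla\phi\in\cO_l(\tau^{-\gamma/2}R_1^{-2}R^{-1}).
\end{equation}
Define
\begin{align*}
b^\sharp&=-\mathcal I\cE_1\in\cZ(l,i+1),\\
\phi^\sharp&=-\mathcal I\big(\cE_2+e^{pb}(e^{pb^\sharp}-1)\big)\in\cZ(l-2,i+1).
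\end{align*}
The errors of $(b+b^\sharp,\phi+\phi^\sharp)$ are exactly
\begin{gather*}
\tau\Big(\nabla\phi\cdot\nabla b^\sharp+\nabla\phi^\sharp\cdot\nabla(b+b^\sharp)+\frac12\Delta\phi^\sharp\Big),\\
\tau\Big(\nabla\phi\cdot\nabla\phi^\sharp+\frac12|\nabla\phi^\sharp|^2-\frac12\Delta b^\sharp-\nabla b\cdot\nabla b^\sharp-\frac12|\nabla b^\sharp|^2\Big).
\end{gather*}
By \eqref{coef} and \eqref{gain}, both belong to $\cZ(l-6,i+2)$. So \eqref{ind} holds for the new pair with $i+1$ in place of $i$.

After $2N$ steps, the errors are in $\cZ(K+2,2N+1)$, which gives \eqref{a4}. The total corrections $b-b^0$ and $\phi-\phi^0$ are in $\cZ(K+6,1)$, so they are bounded together with $K+6$ derivatives. Thus \eqref{a1} and \eqref{a2} follow from \eqref{back}. For the second inequality in \eqref{a2}, use $R_1\ge\tau^a$ and $3\gamma/2+a\le1$.

It remains to check \eqref{a3}. The main term of $\tau\nabla^2\phi$ is $\chi\,(\nabla^2\Phi_0)(y/\tau^a)$, which is bounded by $C_0$. By \eqref{terms}, the terms of $\phi^{\rm in}$ with $j\ge1$ contribute $O(\tau^{1-\gamma/2}R^{\gamma/a-2})=O(\tau^{3\gamma/2})$. All other contributions are $O(\tau^{1-\gamma/2})$.
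\end{proof}

\section{Construction of the imploding solution}\label{S5}
Given $k$, fix $n=k+d$ and $K=2n+2d+1$. Let $X$ be the space with norm
\[
\norm g_X=\sum_{|\alpha|+|\kappa|\le K}\norm{y^\alpha\partial^\kappa g}_{H^1}.
\]
Let $b,\phi$ be given by Proposition \ref{approx}, with $N\ge1$ to be chosen, and put $\va=e^{b+i\phi}$. We look for a solution $v=\va+g$. By \eqref{resid}, equation \eqref{V} is equivalent to
\begin{equation}\label{geq}
\mathcal Lg=\mathcal G(g):=\frac1\tau\mathcal N(g)-\cE\,(\va+g),
\end{equation}
where
\begin{align*}
\mathcal Lg&=i\partial_\tau g+\frac12\Delta g-\frac1\tau F'(\va)g-\cE g,\\
\mathcal N(g)&=F(\va+g)-F(\va)-F'(\va)g .
\end{align*}
The real differential of $F$ is
\[
F'(\va)g=\Big(1+\frac p2\Big)e^{pb}g+\frac p2e^{pb+2i\phi}\bar g .
\]
Since $e^{pb}\lesssim\tau^{-\gamma}$, we can write $\mathcal Lg=i\partial_\tau g+\frac12\Delta g-c_1g-c_2\bar g$ with
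\begin{equation}\label{cj}
|\partial^\kappa c_1|+|\partial^\kappa c_2|\lesssim\tau^{-2-|\kappa|}\qquad(|\kappa|\le K+1).
\end{equation}
The free Schr\"odinger group is strongly continuous on $X$ and on $H^j$. On compact subintervals of $(0,\tau_1]$, the terms with $c_1,c_2$ are bounded perturbations. Hence $\mathcal Lg=0$ has a real-linear propagator $\mathcal U(\tau,\tau')$ on $X$ and on $H^j$, $j\le K+1$.

\subsection{Estimates for the linearized equation}
\begin{Prop}\label{linear}
There is an integer $M$, depending only on $K$, $d$ and $p$, such that
\[
\norm{\mathcal U(\tau,\tau')g}_X\lesssim(\tau')^{-M}\norm g_X\qquad(0<\tau'\le\tau\le\tau_1).
\]
\end{Prop}

The implicit constant may depend on $N$ and $\gamma$, but $M$ does not.

\begin{proof}
We begin with an estimate in $H^1$. By density we may take a solution $g\in C_\tau H^3$ of $\mathcal Lg=0$. Put
\[
Z=g/\va=Z_1+iZ_2,\qquad\rho=e^{2b},\qquad V=\frac p\tau e^{pb},\qquad\partial_\tau^\phi=\partial_\tau+\nabla\phi\cdot\nabla,
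\]
with $Z_1,Z_2$ real. By \eqref{resid} and $F'(\va)g=F(\va)(Z+pZ_1)$, the equation $\mathcal Lg=0$ becomes
\[
i\partial_\tau^\phi Z=\mathcal AZ,\qquad \mathcal AZ:=-\frac1{2\rho}\nabla\cdot(\rho\nabla Z)+VZ_1 .
\]
From \eqref{E1} we have
\[
\partial_\tau\rho+\nabla\cdot(\rho\nabla\phi)=\frac{2\cE_1}\tau\rho,\qquad \partial_\tau^\phi V=\Big(-\frac1\tau-\frac p2\Delta\phi+\frac{p\cE_1}\tau\Big)V .
\]
Consider the energy
\[
I(\tau)=\int\rho\,\mathsf e\,dy,\qquad \mathsf e=\frac12|\nabla Z|^2+VZ_1^2+|Z|^2 .
\]
Then
\[
\frac{dI}{d\tau}=\int\rho\Big(\partial_\tau^\phi\mathsf e+\frac{2\cE_1}\tau\mathsf e\Big)dy .
\]
The integrations by parts here and below are justified by \eqref{a2}, because $\va\partial^\kappa Z\in L^2$ for $|\kappa|\le3$.

Commute $\partial_\tau^\phi$ with $\nabla$. The terms in which $\partial_\tau^\phi$ falls on $Z$ in the first two parts of $\mathsf e$ add up to
\[
2\Re\int\rho\,\overline{\mathcal AZ}\,\partial_\tau^\phi Z\,dy=0 .
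\]
The third part of $\mathsf e$ contributes $-2\int\rho VZ_1Z_2\,dy$. Therefore
\[
\frac{dI}{d\tau}=\int\rho\Big(-\sum_{j,l}\partial_j\partial_l\phi\,\Re(\partial_j\bar Z\,\partial_lZ)+(\partial_\tau^\phi V)Z_1^2-2VZ_1Z_2+\frac{2\cE_1}\tau\mathsf e\Big)dy .
\]
We have $pd<4$, $|\cE_1|\lesssim\tau$ and $0<V\lesssim\tau^{-1-\gamma}$. Together with \eqref{a3}, this gives
\[
\frac{dI}{d\tau}\le\big(2\norm{\nabla^2\phi}_\infty+\norm V_\infty^{1/2}+C\big)I\le\Big(\frac{2C_0}\tau+C\tau^{\gamma-1}+C\tau^{-\frac{1+\gamma}2}\Big)I .
\]
The last two coefficients are integrable at $\tau=0$. Hence $I(\tau)\lesssim(\tau/\tau')^{2C_0}I(\tau')$. Since $\va\nabla Z=\nabla g-g\nabla(b+i\phi)$, \eqref{a2} shows that
\[
\tau^2\norm g_{H^1}^2\lesssim I\lesssim\tau^{-2}\norm g_{H^1}^2 .
\]
We conclude that
\begin{equation}\label{H1}
\norm{\mathcal U(\tau,\tau')}_{H^1\to H^1}\lesssim(\tau')^{-C_0-2}.
\end{equation}

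Now let $g$ be a solution in $X$, and let $|\alpha|+|\kappa|\le K$. Then $\mathcal L(y^\alpha\partial^\kappa g)$ is a sum of terms of two kinds:
\begin{itemize}
\item constant multiples of $y^{\alpha'}\partial^{\kappa'}g$ with $|\alpha'|<|\alpha|$ and $|\alpha'|+|\kappa'|\le K$, coming from $[\Delta,y^\alpha]$;
\item $y^\alpha\partial^{\kappa'}g$ or its conjugate with $|\kappa'|<|\kappa|$, multiplied by a coefficient which is $O(\tau^{-K-3})$ in $W^{1,\infty}$ by \eqref{cj}.
\end{itemize}
We use induction on $(|\alpha|,|\kappa|)$ in the lexicographic order, applying Duhamel's formula and \eqref{H1}. Each step costs at most a factor $(\tau')^{-C_0-K-5}$, and there are at most $(K+1)^2$ steps. So any integer $M\ge(K+1)^2(C_0+K+5)$ will do.
\end{proof}

\subsection{Nonlinear estimates}
\begin{Lem}\label{nonlin}
There is $\ep_0>0$ such that the following holds for $\tau\le\tau_1$. If $\norm g_X,\norm{\tilde g}_X\le\ep_0$, then $|g|\le|\va|/2$ and
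\[
\norm{\mathcal N(g)-\mathcal N(\tilde g)}_X\lesssim\tau^{-K-2}\big(\norm g_X+\norm{\tilde g}_X\big)\norm{g-\tilde g}_X .
\]
\end{Lem}
\begin{proof}
Let $Z=g/\va$ and $\tilde Z=\tilde g/\va$. By \eqref{a2}, for $|\kappa|\le K+1$,
\begin{equation}\label{dZ}
|\partial^\kappa Z|\lesssim\tau^{-|\kappa|}|\va|^{-1}\sum_{\kappa'\le\kappa}|\partial^{\kappa'}g|,\qquad|\partial^\kappa F(\va)|\lesssim\tau^{-1-|\kappa|}|\va| .
\end{equation}
We have $|\va|\gtrsim\J y^{-n}$ and $n+(K+1)/2+d=K$. The Sobolev inequality therefore gives
\begin{equation}\label{Zinf}
\norm{\partial^\kappa Z}_\infty\lesssim\tau^{-|\kappa|}\norm g_X\qquad(|\kappa|\le(K+1)/2).
\end{equation}
In particular $|Z|\le1/2$ if $\ep_0$ is small.

We have $\mathcal N(g)=F(\va)G(Z)$, where $G(Z)=F(1+Z)-1-Z-p\Re Z$. This function is smooth for $|Z|<1$, and $G(0)=G'(0)=0$. With $Z_\theta=\tilde Z+\theta(Z-\tilde Z)$,
\[
\mathcal N(g)-\mathcal N(\tilde g)=F(\va)\int_0^1\!\!\int_0^1G''(\theta'Z_\theta)[Z_\theta,Z-\tilde Z]\,d\theta'd\theta .
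\]
Apply a derivative of order at most $K+1$. Each resulting term is the product of a bounded function, a derivative of $F(\va)$, one derivative of $Z-\tilde Z$, and at least one derivative of $Z_\theta$; derivatives of order zero are allowed. Among the factors involving $Z$ and $\tilde Z$, at most one has order above $(K+1)/2$. We multiply the factor of highest order by the derivative of $F(\va)$ and by the weight $y^\alpha$, and estimate this product in $L^2$ by \eqref{dZ}. The other factors are estimated by \eqref{Zinf}. The total power of $\tau^{-1}$ is at most $K+2$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $M$ be as in Proposition \ref{linear}, and set
\[
N_1=M+K+3,\qquad N=N_1+M+K+d+2 .
\]
These numbers depend only on $k$, $d$ and $p$. Only now do we apply Proposition \ref{approx}, which fixes $\gamma\in(\gamma_0,\gamma_*)$ and $\va$.

By \eqref{a1}, \eqref{a2}, \eqref{a4} and $|\va|\lesssim\tau^{-d}$,
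\[
\norm{\mathcal G(0)}_X=\norm{\cE\va}_X\lesssim\tau^{M+N_1},\qquad\norm{\cE g}_X\lesssim\tau^M\norm g_X .
\]
For small $\tau_0\le\tau_1$, consider the complete metric space of radial functions
\[
\mathcal B=\Big\{g\in C((0,\tau_0];X)\ \Big|\ \sup_\tau\tau^{-N_1}\norm{g(\tau)}_X\le1\Big\},
\]
with the distance given by the same weighted norm. For $g,\tilde g\in\mathcal B$, Lemma \ref{nonlin} yields
\[
\norm{\mathcal G(g)-\mathcal G(\tilde g)}_X\lesssim\tau^M\norm{g-\tilde g}_X .
\]
By Proposition \ref{linear}, the map
\[
g\longmapsto\int_0^\tau\mathcal U(\tau,\tau')\big(-i\mathcal G(g)(\tau')\big)d\tau'
\]
sends $\mathcal B$ into the ball of radius $C\tau_0$, with Lipschitz constant at most $C\tau_0$. For small $\tau_0$ it has a fixed point $g\in\mathcal B$, which solves \eqref{geq}.

Thus $v=\va+g$ is a radial solution of \eqref{V} on $(0,\tau_0]$. Since $n=k+d$ and $K\ge k$, it belongs to $C((0,\tau_0];\Sigma^k)$. By Lemma \ref{nonlin} and \eqref{a1},
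\begin{equation}\label{vsize}
|v(\tau,y)|\sim|\va(\tau,y)|\sim(\tau^a+|y|)^{-\beta}\J y^{\beta-n}.
\end{equation}

Next we find the asymptotic profile. Fix $y\ne0$. By \eqref{E1}, \eqref{a2} and \eqref{a4}, we have $\partial_\tau b=O(\tau^{-\gamma})$. So $b=b_+(y)+O(\tau^{1-\gamma})$ for some $b_+(y)$. Then \eqref{E2} gives $\partial_\tau\phi+\tau^{-1}e^{pb_+}=O(\tau^{-\gamma})$. Hence $\phi+e^{pb_+}\log\tau$ has a limit $\phi_+(y)$. Put $v_+=e^{b_++i\phi_+}$. We have shown that
\[
\va\,e^{i|v_+|^p\log\tau}\to v_+\quad\text{for }y\ne0,\qquad|v_+|\sim|y|^{-\beta}\J y^{\beta-n}.
\]
Since $\beta<d/2$, we have $v_+\in L^2$, and $|\va|\lesssim|v_+|$. Dominated convergence and $\norm{g(\tau)}_2\to0$ give
\begin{equation}\label{vconv}
\norm{v(\tau)-v_+e^{-i|v_+|^p\log\tau}}_2\to0\qquad(\tau\downarrow0).
\end{equation}

Finally, replace $v$ by $v(\theta^2\tau,\theta y)$ with $\theta$ so small that the new solution is defined on $(0,\tau(t_0)]$. This preserves \eqref{vsize}. It also preserves \eqref{vconv}, after $v_+$ is dilated and multiplied by a function of modulus one. Define $u$ by \eqref{uv}. Dilations and multiplication by a quadratic phase act continuously on $\Sigma^k$. So by Lemma \ref{lens}, $u\in C([t_0,\infty);\Sigma^k)$ solves \eqref{NLS}.

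Estimate \eqref{vsize} is \eqref{pointwise}. The size of $\norm{u(t)}_\infty$ follows from $a\beta=\gamma/p$. Since $\log\tau=-(1-2\lambda)\log t-\log(1-2\lambda)$ and $\eta c^p=1-2\lambda$, \eqref{vconv} gives (ii) with
\[
\varphi_+=c\,\overline{v_+}\,e^{-i|v_+|^p\log(1-2\lambda)}.
\]
This completes the proof.\qed

\subsection{Proof of Corollaries \ref{cor1} and \ref{cor2}}
\begin{proof}[\bf Proof of Corollary \ref{cor1}]
We have $d/\beta=(1-\gamma)/((1-\lambda)\gamma)$. Choose $\gamma_0$ so close to $\gamma_*$ that $d/\beta<q$ for all $\gamma\in(\gamma_0,\gamma_*)$, and let $u$ be given by Theorem \ref{main}. Then $|y|^{-\beta}\J y^{\beta-n}\notin L^q$. Assertion (i) follows from \eqref{pointwise} by monotone convergence.

By Theorem \ref{main} (ii), $t^{\frac d2(1-\lambda)}|u(t,t^{1-\lambda}\cdot)|\to|\varphi_+|$ in $L^2$. So any $\varphi\in L^2$ for which the convergence in (ii) holds satisfies $|\varphi|=|\varphi_+|$. It is therefore not in $L^q$. Nor is it in $L^{d/\beta}$, and this space contains $H^{d/2}$.

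For the last assertion, approximate $u(t_0)$ in $\Sigma^k$ by $C_c^\infty$ functions. The corresponding solutions converge to $u(t)$ in $L^2$ for each $t$. If they satisfied \eqref{decay} with a common constant, so would $u$. This contradicts Theorem \ref{main} (i).
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor2}]
Apply Theorem \ref{main} with $\lambda=0$, $\eta=1$, $t_0=1$ and $\gamma_0=2\mu_0/d$. Here $\ell=2d$, $\mu=d\gamma/2$ and $\mu_*=d\gamma_*/2$. For $0<\theta\le1$, the function $\theta^du(1+\theta^2t,\theta x)$ solves \eqref{free} on $[0,\infty)$ and has the stated decay. Its initial value has $H^k$ norm $O(\theta^{d/2})$.
\end{proof}

\appendix
\section{Proof of Lemma \ref{sing}}\label{App}
The form of the equation and the value $A(0)$ are preserved by $\xi\mapsto-\xi$. So we first study solutions on $(0,\delta]$, where $\delta$ is small and $A-j\ge c>0$ on $[0,\delta]$.

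Suppose that $\xi\Psi'=\tilde A\Psi+\tilde G$ on $(0,\delta]$, where $\tilde A\ge c$ is continuous on $[0,\delta]$. Then
\[
\Psi(\xi)=e^{-E(\xi,\delta)}\Psi(\delta)-\int_\xi^\delta e^{-E(\xi,\xi')}\tilde G(\xi')\frac{d\xi'}{\xi'},\qquad E(\xi,\xi')=\int_\xi^{\xi'}\tilde A(\theta)\frac{d\theta}\theta .
\]
The measure $e^{-E(\xi,\xi')}\tilde A(\xi')\,d\xi'/\xi'$ on $[\xi,\delta]$ has mass less than $1$. As $\xi\downarrow0$, it converges to the Dirac mass at $0$. Hence
\begin{equation}\label{app1}
|\Psi(\xi)|\le|\Psi(\delta)|+c^{-1}\sup_{[\xi,\delta]}|\tilde G|,\qquad \Psi(0+)=-\frac{\tilde G(0+)}{\tilde A(0)},
\end{equation}
where the second statement holds whenever $\tilde G(0+)$ exists.

Apply \eqref{app1} with $\Psi=\Phi'$ and $\tilde G=B\Phi+G$. Since $|\Phi(\xi)-\Phi(\delta)|\le\delta\sup_{[\xi,\delta]}|\Phi'|$, for small $\delta$ we obtain
\begin{equation}\label{app2}
\sup_{(0,\delta]}|\Phi'|\le C\big(|\Phi'(\delta)|+|\Phi(\delta)|+\sup|G|\big),
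\end{equation}
with $C$ independent of $\delta$. So $\Phi(0+)$ exists, and then so does $\Phi'(0+)$.

Differentiating the equation $i\le j$ times gives
\[
\xi(\Phi^{(i+1)})'=(A-i)\Phi^{(i+1)}+G_i .
\]
Here $G_i$ is built from $\Phi,\dots,\Phi^{(i)}$ and from derivatives of $A,B,G$ of order at most $i$. By \eqref{app1} and induction, the limits of $\Phi',\dots,\Phi^{(j+1)}$ at $0$ exist. They are determined by $\Phi(0+)$, through a recursion which is the same on both sides of $0$.

It remains to find a solution on $(0,\delta]$ with a prescribed value of $\Phi(0+)$. Take the solutions with $\Phi'(\delta)=0$. The map $\Phi(\delta)\mapsto\Phi(0+)$ is affine. By \eqref{app2} with $G=0$, its slope is $1+O(\delta)$, so it is onto for small $\delta$. Choosing $\Phi(0+)=\Phi(0-)$ gives the required $C^{j+1}$ extension.\qed

\end{document}
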